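\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\bk}{\Bbbk}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\vect}{\mathrm{Vec}}
\newcommand{\svect}{\mathrm{sVec}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\sVect}{\mathrm{sVect}}
\newcommand{\Spt}{\mathrm{Sp}}
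\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Sq}{Sq}

\begin{document}

\title{\huge Fermion parity and higher Tannaka-Krein duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\CS=(\CS_1,\CS_2,\dots)$ be a tower of symmetric monoidal higher categories with a fermion parity symmetry, for example any tower built functorially from super vector spaces. We show that, for infinitely many $n$, some $\Zb/2$-graded extension of $\CS_n$ has no fiber functor to $\CS_n$. No semisimplicity, finiteness or dualizability is assumed. In particular, no such tower is a universal target in the sense of Hopkins. We also show that the absolute Galois anima of $\mathbb C$, defined by means of all presentable higher categories, has infinitely many nonzero homotopy groups.
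\end{abstract}

\tableofcontents

\section{Introduction}

Tannaka-Krein duality recovers a finite group from the forgetful functor on its representations. Deligne's theorem \cite{Del02} turns this into a classification: every symmetric fusion category over $\mathbb C$ has a fiber functor to the category $\svect$ of super vector spaces, and so comes from a finite super group. One categorical level higher, Huang and Zhang \cite{HZ23} recovered a finite 2-group from its forgetful 2-functor, and D\'ecoppet and Yu \cite{DY23} constructed a fiber 2-functor to $2\svect$ on every symmetric fusion 2-category. Thus bosons and fermions suffice at the first two levels. We ask whether, with the right notion of a higher vector space, they can suffice at all levels.

There are many candidates for this notion. The smallest consists of finite semisimple $n$-categories \cite{GJF19}. A much larger one consists of presentable linear $n$-categories \cite{Ste20}, and it has differential graded variants. The choice matters, because a fiber functor that is missing in a small target can exist in a larger one. For instance, $\svect$ has no fiber functor to vector spaces, but it has one to 2-periodic complexes.

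In the semisimple setting the answer is understood to be negative. Freed, Scheimbauer and Teleman \cite{FST26} constructed an extension of the 3-category of fusion supercategories with 24 invertible objects. Johnson-Freyd and Reutter have announced a semisimple algebraic closure at all levels, together with a description of its higher Galois group \cite{JF21}; this refines a speculation in \cite{JF17}. Their closure satisfies Hopkins' criterion for a universal target of topological field theories: its Picard spectrum is the Brown-Comenetz dual of the sphere (see \cite{FH21,FST26}).

These results depend on classifying invertible objects, and much less is known without semisimplicity. Keidar \cite{Kei26} attached a Galois anima to the tower of presentable $\mathbb C$-linear higher categories and proved that its 2-truncation is $K(\Zb/2,2)$, corresponding to super vector spaces. He observes that computing all of it by his methods requires a classification of invertible presentable $n$-categories, which seems out of reach \cite[Section 1.4]{Kei26}. We know of no earlier result on its homotopy groups above degree 2.

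We answer the question in all of these settings at once, without classifying any invertible objects. The obstruction is the parity automorphism $(-1)^F$, which every tower built functorially from $\svect$ inherits. Our results are the following.
\begin{itemize}
\item If a tower $\CS$ has a fermion parity, then for infinitely many $n$ there is a $\Zb/2$-graded symmetric extension of $\CS_n$ with no fiber functor to $\CS_n$ (Theorem \ref{thm:main}). These extensions are not deloopings of lower ones. The theorem also applies after any $\pi$-finite Galois extension, so no such extension repairs the failure.
\item For a tower built from super vector spaces, there are infinitely many $n$ for which the invertible objects of $\CS_n$ are not in bijection with the characters of the $n$-th stable stem via their partition functions (Theorem \ref{thm:hopkins}).
\item The presentable Galois anima of $\mathbb C$ has nonzero 2-primary homotopy in infinitely many degrees (Theorem \ref{thm:galois}). In particular, the Galois closure is not reached at any finite categorical level.
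\item For every $m\geq 5$, Tannaka-Krein reconstruction over presentable super higher categories fails for some finite $m$-group (Corollary \ref{cor:TK}).
\end{itemize}
This falls short of computing the Galois anima. In particular, we do not decide whether it is trivial at odd primes.

The idea of the proof is that graded extensions of $\CS$ are dual to the cells of the Brown-Comenetz dual of its Picard spectrum. If Deligne's theorem held at all large levels, this dual would be a finite-dimensional spectrum. Fermion parity would act on it nontrivially, and the Segal conjecture for $\Zb/2$, proved by Lin \cite{Lin80}, forbids this.

The homotopy theory that we use has well-known relatives. Lee \cite{Lee92} deduced from the Segal conjecture that $K(\Zb/p,m)$ has trivial stable cohomotopy for $m\geq2$, and Lemma \ref{lem:K2} is a twisted form of this fact. See \cite{Car23} for related results on the Picard spectrum of the sphere. The passage from one Eilenberg-MacLane space to finite Postnikov towers follows the use of Zabrodsky's lemma in \cite{Mil84}, and our conclusion resembles the theorem of McGibbon and Neisendorfer \cite{MN84}. The dictionary between graded extensions and Picard spectra is the higher Kummer theory of Johnson-Freyd--Reutter and of Keidar.

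\smallskip
Section \ref{sec:preliminary} collects the background from stable homotopy theory. In Section \ref{sec:towers} we introduce towers, their graded extensions and fermion parity, and we locate the first obstruction by a computation with Steenrod squares. Section \ref{sec:main} proves the main theorem. Section \ref{sec:applications} applies it to universal targets, Galois groups and reconstruction.

\medskip
\noindent\textbf{Notations and Conventions.} We fix a separably closed field $\bk$ of characteristic different from 2, and $p$ denotes a prime. We write $\vect,\svect$ for finite-dimensional (super) vector spaces, and $\Vect,\sVect$ for arbitrary ones. We use the language of $\infty$-categories \cite{Lur17}; `anima' means space. The sphere spectrum is $\Sph$, the Hopf map is $\eta\in\pi_1\Sph$, mapping spectra are denoted by $\map(-,-)$, and $E^\wedge_p$ is the $p$-completion of $E$. A spectrum is \emph{coconnective} if its positive homotopy groups vanish. A space is \emph{truncated} if its homotopy groups vanish in all large degrees.

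\section{Preliminaries}\label{sec:preliminary}

The material of this section is standard.

\subsection{Local systems of spectra}\label{sec:local}

Let $X$ be a pointed connected space. A \emph{local system} on $X$ is a functor $P\colon X\to\Spt$, or equivalently a spectrum with an action of $\Omega X$. We use the same letter for a local system and its value at the base point.

Let $z\in\pi_j(X)$ with $j\geq2$. Monodromy gives a pointed map $S^{j-1}\to\Omega X\to\Aut(P)$. Subtracting the identity, we obtain a map of spectra
\[
d_z\colon \Sigma^{j-1}P\to P .
\]
It commutes with maps of local systems, and it is zero when $P$ is constant.

\subsection{Brown-Comenetz duality}

For a divisible abelian group $D$, the spectrum $I_D$ is characterized by $[E,I_D]=\Hom(\pi_0E,D)$. We write $IE=\map(E,I_{\Qb/\Zb})$, so that
\[
\pi_i(IE)=\Hom(\pi_{-i}E,\Qb/\Zb).
\]
The natural map $E\to IIE$ is injective on homotopy groups. If $E$ is a local system, then so is $IE$, and the operators $d_z$ on $E$ and on $IE$ are dual to each other up to sign.

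\begin{defn}
For a coconnective spectrum $P$, we put
\[
h^m(P;p)=[H\Fb_p,\Sigma^mP],\qquad M_p(P)=(IP)^\wedge_p .
\]
\end{defn}

The spectrum $M_p(P)$ is connective and $p$-complete.

\begin{lem}\label{lem:homology}
There is an isomorphism $H_m(M_p(P);\Fb_p)\simeq\Hom(h^m(P;p),\Qb/\Zb)$ for every $m$.
\end{lem}

\begin{proof}
Evaluation gives a map $F\otimes IP\to I\map(F,P)$, natural in the spectrum $F$. It is an equivalence when $F$ is finite. If $F$ is $N$-connective, then both sides are $N$-connective, because $P$ is coconnective. Since $H\Fb_p$ has a cell structure with finite skeleta, the map is an equivalence for $F=H\Fb_p$. Now take $\pi_m$, and note that $p$-completion does not change mod $p$ homology.
\end{proof}

\subsection{The Tate construction}\label{sec:tate}

Let $f\colon Y'\to Y$ be a map of spaces whose fibers are finite groupoids. The pullback $f^*$ of local systems has a left adjoint $f_!$ and a right adjoint $f_*$, and there is a norm map $f_!\to f_*$ compatible with base change \cite[Section I.1]{NS18}. For $f\colon BC_p\to\ast$, its cofiber is the Tate construction $(-)^{tC_p}$. This functor is exact. It vanishes on induced $C_p$-spectra and on spectra on which $p$ is invertible.

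For a spectrum $E$ with trivial action, we denote the canonical map by
\[
\gamma_E\colon E\to E^{hC_p}\to E^{tC_p}.
\]
We need the theorem of Lin \cite{Lin80} and Gunawardena \cite{Gun80} in the following form.

\begin{thm}[{\cite[Definition III.1.4 and Theorem III.1.7]{NS18}}]\label{thm:lin}
There is a natural map $\Delta_E\colon E\to(E^{\otimes p})^{tC_p}$ with $\Delta_\Sph=\gamma_\Sph$. If $E$ is bounded below, then $\Delta_E$ exhibits its target as the $p$-completion of $E$.
\end{thm}

\subsection{Super vector spaces as an obstruction class}

The following example is the model for Section \ref{sec:towers}. The invertible objects and equivalences of $2\vect$ form the spectrum $\Sigma^2H\bk^\times$. A symmetric monoidal structure on $\Zb/2$-graded vector spaces, compatible with the grading, is a symmetric monoidal functor $\Zb/2\to2\vect$. Such structures are therefore classified by
\[
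[H\Fb_2,\Sigma^2H\bk^\times]\simeq\Zb/2 .
\]
The zero class gives the representations of $\Zb/2$, which have a fiber functor to $\vect$. The nonzero class $(-1)^{\Sq^2}$ gives $\svect$, which has none.

\section{Towers and their graded extensions}\label{sec:towers}

\subsection{Towers and Picard spectra}

\begin{defn}
A \emph{tower} over $\bk$ is a sequence $\CS=(\CS_n)_{n\geq1}$, where $\CS_n$ is a symmetric monoidal $(\infty,n)$-category, together with symmetric monoidal equivalences
\[
\End_{\CS_{n+1}}(\one)\simeq\CS_n,\qquad \End_{\CS_1}(\one)\simeq\bk .
\]
We require that the underlying $\infty$-category of each $\CS_n$ has finite coproducts, and that the tensor product preserves them in each variable.
\end{defn}

Let $\pic(\CS_n)$ be the connective spectrum of invertible objects of $\CS_n$, and let $\Pic(\CS_n)$ be its group of components. The equivalences $\tau_{\geq0}\Omega\pic(\CS_{n+1})\simeq\pic(\CS_n)$ define a coconnective spectrum $\pic(\CS)$ with
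\[
\tau_{\geq0}\Sigma^n\pic(\CS)\simeq\pic(\CS_n),\qquad
\pi_0\pic(\CS)=\bk^\times,\qquad
\pi_{-n}\pic(\CS)=\Pic(\CS_n).
\]
We call it the \emph{Picard spectrum} of $\CS$.

\begin{rem}
Our arguments use only the underlying symmetric monoidal $\infty$-categories and the spectrum $\pic(\CS)$. They are therefore independent of the model of higher categories and of conventions about size.
\end{rem}

\begin{expl}\label{expl:semisimple}
Repeated delooping and condensation completion \cite{GJF19} give the semisimple towers $(n\vect)_n$ and $(n\svect)_n$.
\end{expl}

\begin{expl}\label{expl:presentable}
Fix an uncountable regular cardinal $\kappa$, and let $\mathrm{Pr}$ be the $\infty$-category of $\kappa$-compactly generated presentable $\infty$-categories, as in \cite{Kei26}. A commutative algebra $\CS_1$ in $\mathrm{Pr}$ with $\End(\one)=\bk$ generates a \emph{presentable tower} by the rule $\CS_{n+1}=\Mod_{\CS_n}(\mathrm{Pr})$. We may take $\CS_1$ to be $\Vect$, $\sVect$, or the connective or unbounded derived category of either.
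\end{expl}

\subsection{Graded extensions and fiber functors}

\begin{defn}
For a tower $\CS$ we write $H^m(\CS;\Zb/p)=h^m(\pic(\CS);p)$.
\end{defn}

Let $n\geq0$. Since $H\Fb_p$ is connective, a class $\varphi\in H^{n+1}(\CS;\Zb/p)$ is an equivalence class of symmetric monoidal functors $\varphi\colon\Zb/p\to\CS_{n+1}$. Equip $\fun(\Zb/p,\CS_{n+1})$ with Day convolution. Its commutative algebras are the lax symmetric monoidal functors \cite[Section 2.2.6]{Lur17}, and the coproduct functor to $\CS_{n+1}$ is symmetric monoidal. Hence
\[
\CE_\varphi=\coprod_{i\in\Zb/p}\varphi(i)
\]
is a commutative algebra in $\CS_{n+1}$.

\begin{defn}
We call $\CE_\varphi$ a \emph{$\Zb/p$-graded extension} of $\CS_n$. A \emph{fiber functor} on it is a map of commutative algebras $\CE_\varphi\to\one$ in $\CS_{n+1}$.
\end{defn}

In Examples \ref{expl:semisimple} and \ref{expl:presentable}, the objects of $\CS_{n+1}$ are $\CS_n$-linear $n$-categories, and $\one$ is $\CS_n$. Then $\CE_\varphi$ is a $\Zb/p$-graded symmetric monoidal $n$-category with trivial component $\CS_n$, and a fiber functor is an $\CS_n$-linear symmetric monoidal functor $\CE_\varphi\to\CS_n$. The endomorphisms of the unit of $\CE_\varphi$ are still $\CS_{n-1}$, so the extension is new at level $n$. In the semisimple towers, $\CE_\varphi$ is a symmetric fusion $n$-category.

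\begin{lem}\label{lem:kummer}
The extension $\CE_\varphi$ has a fiber functor if and only if $\varphi=0$.
\end{lem}

\begin{proof}
The coproduct functor is symmetric monoidal and left adjoint to the constant functor, so the adjunction lifts to commutative algebras. A fiber functor is therefore a symmetric monoidal natural transformation from $\varphi$ to the constant functor $\one$. Both functors are strong monoidal, and every object of $\Zb/p$ is invertible, hence dualizable. Such a transformation is thus an equivalence, that is, a null-homotopy of $\varphi$.
\end{proof}

\subsection{Fermion parity}

Let $X$ be a pointed connected space. An \emph{$X$-symmetry} of a tower $\CS$ is a local system of towers on $X$ whose value at the base point is $\CS$. It makes $\pic(\CS)$ a local system of spectra.

An element $z\in\pi_2(X)$ acts on $\CS_1$ as a monoidal natural automorphism of the identity functor. Its component $z_\psi$ at an invertible object $\psi$ is a scalar. By construction, this scalar is the image of $\psi$ under
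\begin{equation}\label{eq:dz}
d_z\colon \pi_{-1}\pic(\CS)=\Pic(\CS_1)\to\pi_0\pic(\CS)=\bk^\times .
\end{equation}

\begin{defn}\label{defn:parity}
A \emph{fermion parity} on a tower $\CS$ consists of
\begin{enumerate}[(1)]
\item an $X$-symmetry of $\CS$, where $X$ is truncated;
\item an element $z\in\pi_2(X)$ of finite order;
\item an object $\psi\in\CS_1$ such that $\psi\otimes\psi\simeq\one$ and $z_\psi=-1$.
\end{enumerate}
It is \emph{strict} if $X=K(\Zb/2,2)$.
\end{defn}

\begin{expl}\label{expl:strict}
The symmetric monoidal auto-equivalences of $\svect$ form a 2-group, in which the identity functor has automorphism group $\{1,(-1)^F\}$. This gives a local system on $K(\Zb/2,2)$ with value $\svect$. Hence every tower that depends functorially on $\svect$ and contains its odd line has a strict fermion parity. This includes $(n\svect)_n$ and the presentable towers generated by $\sVect$ and its derived categories. In characteristic $\ell>2$, the same applies to towers built from the Verlinde category $\mathrm{Ver}_\ell=\mathrm{Ver}_\ell^+\boxtimes\svect$ of \cite{Ost20}.
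\end{expl}

\begin{expl}\label{expl:repair}
One may try to repair a missing fiber functor by passing to a Galois extension. Let $X$ be simply connected and $\pi$-finite. Suppose $\CS$ has an $X$-symmetry which acts on $\CS_1=\sVect$ through a nontrivial map $X\to K(\Zb/2,2)$. This is the situation for a connected $\pi$-finite Galois extension of the tower of $\Vect$ that contains $\sVect$. The group $\pi_2(X)$ is finite and surjects onto $\Zb/2$, so $\CS$ again has a fermion parity. It need not be strict.
\end{expl}

\begin{lem}\label{lem:dual_parity}
Suppose $\CS$ has a fermion parity, and put $M=M_2(\pic(\CS))$. Then $d_z\colon\pi_0M\to\pi_1M$ is nonzero.
\end{lem}

\begin{proof}
Let $Q$ be the fiber of multiplication by 2 on $\pic(\CS)$, so that $IQ\simeq M/2$. The class of $\psi$ has order 2 and therefore lifts to $\pi_{-1}Q$. By \eqref{eq:dz}, $d_z$ is nonzero on this lift. Dually, $d_z\colon\pi_0(M/2)\to\pi_1(M/2)$ is nonzero. Since $M$ is connective, $\pi_0M\to\pi_0(M/2)$ is surjective, and the claim follows.
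\end{proof}

\subsection{The first obstruction}

For a strict fermion parity, a single Adem relation shows that Deligne's theorem fails early.

\begin{prop}\label{prop:first}
If $\CS$ has a strict fermion parity, then $H^m(\CS;\Zb/2)\neq0$ for some $1\leq m\leq4$.
\end{prop}

\begin{proof}
Suppose not. Put $K=K(\Zb/2,2)$ and $M=M_2(\pic(\CS))$, and take all cohomology with coefficients in $\Fb_2$. We have $H^0(\CS;\Zb/2)=\Hom(\Zb/2,\bk^\times)=\Zb/2$. By Lemma \ref{lem:homology}, the mod 2 homology of $M$ is $\Fb_2$ in degree 0 and vanishes in degrees 1 to 4. So there is a map $u\colon\Sph^\wedge_2\to M$ with 5-connective cofiber. In particular, $\pi_0M=\Zb_2u$, where $\Zb_2$ denotes the 2-adic integers, and $\pi_1M=\{0,\eta u\}$. Lemma \ref{lem:dual_parity} gives $d_zu=\eta u$.

Let $N$ be the colimit of the local system $M$ over $K$. Then $H^*(N)$ is a module over $H^*(K)$, and the Cartan formula holds for this module structure. Let $U$ generate $H^0(N)$. By the spectral sequence $H^s(K;H^t(M))\Rightarrow H^{s+t}(N)$, the map
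\[
H^s(K)\to H^s(N),\qquad x\mapsto xU,
\]
is bijective for $s\leq4$ and injective for $s=5$. Let $\iota\in H^2(K)$ be the fundamental class. By Serre's computation, $H^1(K)=0$, and $H^s(K)$ has the following bases for $s=2,3,4,5$:
\[
\{\iota\},\qquad\{\Sq^1\iota\},\qquad\{\iota^2\},\qquad\{\iota\Sq^1\iota,\ \Sq^2\Sq^1\iota\}.
\]

The map $M\to N$ is a map of local systems with constant target, so it kills $d_zu=\eta u$. Thus the bottom cell of $N$ extends over the cone of $\eta$, and $\Sq^2U\neq0$. It follows that
\[
\Sq^1U=0,\qquad \Sq^2U=\iota U,\qquad \Sq^3U=(\Sq^1\iota)U,\qquad \Sq^4U=c\,\iota^2U
\]
for some $c\in\Fb_2$. Hence $\Sq^5U=\Sq^1\Sq^4U=0$. The Adem relation $\Sq^2\Sq^3=\Sq^5+\Sq^4\Sq^1$ now gives
\[
0=\Sq^2\Sq^3U=(\Sq^2\Sq^1\iota+\iota\Sq^1\iota)\,U .
\]
This contradicts injectivity in degree 5.
\end{proof}

\section{Failure of Deligne's theorem at infinitely many levels}\label{sec:main}

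Proposition \ref{prop:first} leaves open the possibility that there are only a few exceptional levels, or that one further extension removes all obstructions. We now exclude both.

\begin{thm}\label{thm:main}
Let $\CS$ be a tower with a fermion parity. Then $H^m(\CS;\Zb/2)\neq0$ for infinitely many $m$. Equivalently, for infinitely many $n$ there is a $\Zb/2$-graded extension of $\CS_n$ that has no fiber functor.
\end{thm}

The proof has three steps, and we carry them out at an arbitrary prime $p$. Let $\CB\subset\Spt$ be the full subcategory of bounded below $p$-complete spectra whose mod $p$ homology is concentrated in finitely many degrees. The homology groups may be infinite-dimensional. This generality is needed because we have no control over the size of $\Pic(\CS_n)$.

\medskip
\noindent\textbf{Step 1}: The Tate construction fixes every object of $\CB$.
\smallskip

\begin{lem}\label{lem:tate}
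For every $M\in\CB$, the map $\gamma_M\colon M\to M^{tC_p}$ is an equivalence.
\end{lem}

\begin{proof}
First let $W=\bigoplus_J\Sph$ for a set $J$. Then $W^{\otimes p}=\bigoplus_{J^p}\Sph$, and $C_p$ acts freely on the complement of the diagonal of $J^p$. So the diagonal $i\colon W\to W^{\otimes p}$ is an equivariant map with induced cofiber, and $i^{tC_p}$ is an equivalence. The maps $i^{tC_p}\circ\gamma_W$ and $\Delta_W$ agree on each summand $\Sph$ by naturality, so they are homotopic. By Theorem \ref{thm:lin}, $\gamma_W$ is a $p$-completion.

Since $p$ is invertible on the cofiber of $W\to W^\wedge_p$, this map induces an equivalence of Tate constructions. Hence $\gamma$ is an equivalence for $W^\wedge_p$. By exactness, it suffices to show that every $M\in\CB$ is a finite extension of shifts of such spectra.

Suppose $H_*(M;\Fb_p)$ is concentrated in degrees $a,\dots,b$. The spectrum $M/p$ is bounded below and its integral homology is $H_*(M;\Fb_p)$, so it is $a$-connective by the Hurewicz theorem. Thus $\pi_i(M)/p=0$ for $i<a$. These homotopy groups are derived $p$-complete, so they vanish, and $M$ is $a$-connective. In particular, $M=0$ if all its mod $p$ homology vanishes.

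By the Hurewicz theorem again, $\pi_aM\to H_a(M;\Fb_p)$ is surjective. Lifting a basis gives a map $\Sigma^aW^\wedge_p\to M$ which is an isomorphism on $H_a(-;\Fb_p)$. Its cofiber lies in $\CB$ and has homology in degrees $a+1,\dots,b$. We conclude by induction on $b-a$.
\end{proof}

\medskip
\noindent\textbf{Step 2}: Local systems with values in $\CB$ are constant.
\smallskip

Call a space $Y$ \emph{invisible} if the constant functor $c\colon\CB\to\fun(Y,\CB)$ is an equivalence.

\begin{lem}\label{lem:K2}
The space $K=K(\Zb/p,2)$ is invisible.
\end{lem}

\begin{proof}
The base point $f\colon\ast\to K$ has fibers $BC_p$. Let $T\colon\Spt\to\fun(K,\Spt)$ be the cofiber of the norm map $f_!\to f_*$. For a local system $N$ on $K$, there is a natural map
\begin{equation}\label{eq:unit}
N\to f_*f^*N\to Tf^*N .
\end{equation}
Let $x\in K$, and let $F_x\simeq BC_p$ be the homotopy fiber of $f$ over $x$. The composite $F_x\to\ast\to K$ comes with a homotopy to the constant map at $x$. This identifies the restriction of $f^*N$ to $F_x$ with the constant system $N_x$. By base change, the value of \eqref{eq:unit} at $x$ is then $\gamma_{N_x}$.

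By Lemma \ref{lem:tate}, \eqref{eq:unit} is an equivalence whenever $N$ takes values in $\CB$. So $Tf^*\simeq\id$ on $\fun(K,\CB)$. We also have $f^*c\simeq\id$, and therefore $T\simeq Tf^*c\simeq c$ on $\CB$. It follows that $cf^*\simeq Tf^*\simeq\id$, so $c$ and $f^*$ are inverse equivalences.
\end{proof}

\begin{lem}\label{lem:closure}
\begin{enumerate}[(1)]
\item Suppose $g\colon Y'\to Y$ has invisible fibers. Then $Y'$ is invisible if and only if $Y$ is.
\item A filtered colimit of invisible spaces is invisible.
\item A simply connected space whose homotopy groups are uniquely $p$-divisible is invisible.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The space $Y'$ is the colimit over $y\in Y$ of the fibers $Y'_y$. Hence $g^*$ is the equivalence
\[
\fun(Y,\CB)=\lim_{y\in Y}\CB\to\lim_{y\in Y}\fun(Y'_y,\CB)=\fun(Y',\CB).
\]

(2) The functor $\fun(-,\CB)$ takes colimits to limits, and filtered categories are weakly contractible.

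(3) For such a space $Y$, the loop space $\Omega Y$ is connected and simple, with homotopy groups that are $\Zb[1/p]$-modules. So it has trivial reduced mod $p$ homology, and $\Sigma^\infty_+\Omega Y\to\Sph$ becomes an equivalence of ring spectra after $p$-completion. Local systems of $p$-complete spectra on $Y$ are $p$-complete modules over $\Sigma^\infty_+\Omega Y$. Thus the constant functor is an equivalence for $p$-complete spectra, and hence for the full subcategory $\CB$.
\end{proof}

\begin{prop}\label{prop:invisible}
Let $Y$ be a simply connected space. Suppose that $\pi_2(Y)$ is a torsion group and that $\pi_j(Y)$ is uniquely $p$-divisible for all large $j$. Then $Y$ is invisible.
\end{prop}

\begin{proof}
For every prime $\ell$, the space $K(\Zb/\ell,2)$ is invisible, by Lemma \ref{lem:K2} if $\ell=p$ and by Lemma \ref{lem:closure}(3) otherwise. By Lemma \ref{lem:closure}(1) and (2), $K(A,2)$ is invisible for every finite abelian group $A$, and then for every torsion abelian group $A$. The path fibration and Lemma \ref{lem:closure}(1) show that $K(A,m+1)$ is invisible whenever $K(A,m)$ is.

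Let $A$ be any abelian group, with torsion subgroup $A_t$. The cokernel $C$ of $A/A_t\hookrightarrow A\otimes\Qb$ is torsion. The fiber sequences
\[
K(C,2)\to K(A/A_t,3)\to K(A\otimes\Qb,3),\qquad
K(A_t,3)\to K(A,3)\to K(A/A_t,3)
\]
show that $K(A,3)$ is invisible. Hence so is $K(A,m)$ for every $m\geq3$.

By induction, every Postnikov truncation $\tau_{\leq d}Y$ is invisible. For large $d$, the fiber of $Y\to\tau_{\leq d}Y$ is invisible by Lemma \ref{lem:closure}(3). Thus $Y$ is invisible.
\end{proof}

\medskip
\noindent\textbf{Step 3}: A nontrivial symmetry forces infinitely many extensions.
\smallskip

\begin{prop}\label{prop:spectral}
Let $X$ be a pointed connected space such that $\pi_j(X)$ is uniquely $p$-divisible for all large $j$. Let $P$ be a local system of coconnective spectra on $X$, and suppose that $h^m(P;p)=0$ for all large $m$. Let $z\in\pi_j(X)$, where either $j\geq3$, or $j=2$ and $z$ has finite order. Then $d_z$ vanishes on every element of $\pi_*P$ of $p$-power order.
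\end{prop}

\begin{proof}
Let $\widetilde X$ be the universal cover of $X$. Let $Y$ be the pullback of $\widetilde X\to K(\pi_2X,2)$ along the map induced by the inclusion of the torsion subgroup of $\pi_2X$. Then $z$ comes from $\pi_j(Y)$, and $Y$ is invisible by Proposition \ref{prop:invisible}. We pull everything back to $Y$.

By Lemma \ref{lem:homology}, the local system $M=M_p(P)$ takes values in $\CB$. Hence it is constant.

Let $x\in\pi_*P$ with $p^ax=0$, and let $Q$ be the fiber of $p^a\colon P\to P$. The local system $IQ\simeq M/p^a$ is constant, and therefore so is $IIQ$. The map of local systems $Q\to IIQ$ is injective on homotopy groups, so $d_z=0$ on $\pi_*Q$. Since $x$ lifts to $\pi_*Q$, we get $d_zx=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $H^m(\CS;\Zb/2)=0$ for all large $m$. Apply Proposition \ref{prop:spectral} with $p=2$ and $P=\pic(\CS)$. The class $\psi\in\pi_{-1}P$ has order 2, so $d_z$ vanishes on it. By \eqref{eq:dz}, this says that $z_\psi=1$, contrary to Definition \ref{defn:parity}. The second formulation follows from Lemma \ref{lem:kummer}.
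\end{proof}

\begin{rem}\label{rem:sharp}
Neither hypothesis on $(X,z)$ can be dropped from Proposition \ref{prop:spectral}. The $J$-homomorphism makes $P=I\Sph$ a local system on $BSO$, and hence on $BSO(2)=K(\Zb,2)$. In both cases the generator of $\pi_2$ acts by $\eta$, which is nonzero on $\pi_{-1}P=\Zb/2$, although $h^m(P;2)=0$ for $m\geq1$. The first space is not truncated, and in the second the generator has infinite order.

The second case is relevant to 2-periodic complexes. The Galois anima of $\mathrm{Pr}_{\mathcal D(\mathbb C)}$ is $K(\widehat\Zb,2)$ \cite[Theorem C]{Kei26}, and our theorem does not apply to the tower generated by its Galois closure.
\end{rem}

\section{Universal targets, Galois groups and reconstruction}\label{sec:applications}

In this section $\bk$ has characteristic zero.

\subsection{Universal targets}

The identification $\pi_0\pic(\CS)=\bk^\times$ defines a map $\chi\colon\pic(\CS)\to I_{\bk^\times}$. On homotopy groups it gives homomorphisms
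\[
\chi_n\colon\Pic(\CS_n)\to\Hom(\pi_n\Sph,\bk^\times),
\]
which send an invertible object to the partition function of the associated invertible framed field theory. Hopkins' criterion asks that every $\chi_n$ be bijective.

Since $h^m(I_{\bk^\times};2)=0$ for $m\geq1$, Theorem \ref{thm:main} shows that no tower with a fermion parity satisfies this criterion. For towers of super vector spaces, it cannot even hold from some level on.

\begin{thm}\label{thm:hopkins}
Let $\CS$ be a tower with a fermion parity such that $\chi_1$ is bijective, as is the case when $\CS_1$ is $\svect$ or $\sVect$. Then $\chi_n$ fails to be bijective for infinitely many $n$.
\end{thm}

\begin{proof}
Suppose not. Then $C=I(\fib\chi)$ has finitely many nonzero homotopy groups. It is 2-connective, because $\chi$ is bijective on $\pi_0$ and $\pi_{-1}$.

Put $M=M_2(\pic(\CS))$. By Lemma \ref{lem:homology}, the mod 2 homology of $M_2(I_{\bk^\times})$ is $\Fb_2$ in degree 0, so this spectrum is $\Sph^\wedge_2$. Dualizing $\chi$ therefore gives a cofiber sequence
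\[
\Sph^\wedge_2\xrightarrow{\ u\ }M\to C^\wedge_2 ,
\]
and $u$ is surjective on $\pi_1$.

Write $D=\map(-,\Sph^\wedge_2)$. A theorem of Margolis \cite{Mar74} says that $\map(H\Fb_2,\Sph)=0$, so $D(H\Fb_2)=0$. The spectrum $C/2$ has finitely many nonzero homotopy groups, all killed by 4. It is thus a finite extension of sums of shifts of $H\Fb_2$, and $D(C/2)=0$. As $DC$ is 2-complete, we get $D(C^\wedge_2)\simeq DC=0$. Hence $Du$ is an equivalence.

It follows that $DDM\simeq\Sph^\wedge_2$, and that the natural map $\rho\colon M\to DDM$ becomes an equivalence after composing with $u$. Since $u$ is surjective on $\pi_1$, the map $\rho$ is injective on $\pi_1$.

Now $\rho$ is a map of local systems, and its target takes values in $\CB$. Over the space $Y$ from the proof of Proposition \ref{prop:spectral}, the target is constant. Hence $\rho\circ d_z=0$, and $d_z\colon\pi_0M\to\pi_1M$ is zero. This contradicts Lemma \ref{lem:dual_parity}.
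\end{proof}

\subsection{The presentable Galois anima}

Let $\CR$ be the presentable tower generated by $\Vect$ or by the connective derived category of $\bk$. We use the following results of Keidar \cite{Kei26}.
\begin{enumerate}[(K1)]
\item The Galois animae of the $\CR_n$, which classify their $\pi$-finite Galois extensions, assemble into a pro-$\pi$-finite space $\Pi=\Pi_{<\infty}\CR$. Its 2-truncation is $K(\Zb/2,2)$. The corresponding extension of $\CR_1$ is the category of super objects with its parity symmetry (Theorems A and C, Proposition 1.2, Example 1.6 and Remark 1.10 of \cite{Kei26}).
\item The $\pi$-torsion units of the Galois closure form a local system on the Galois anima, called the cyclotomic local system. At level $n$ its fiber is $\tau_{\geq0}\Sigma^nI_{\Qb/\Zb}$, and successive levels are related by looping (Sections 1.2, 4.4 and 5 of \cite{Kei26}).
\end{enumerate}

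\begin{thm}\label{thm:galois}
The profinite group $\pi_j(\Pi)$ has nonzero pro-2 part for infinitely many $j$.
\end{thm}

\begin{proof}
Let $X$ be the limit of the pro-space $\Pi$. Cofiltered limits of $\pi$-finite spaces commute with homotopy groups, so $\pi_j(X)$ is the group underlying $\pi_j(\Pi)$. By (K1), $X$ is simply connected and $\pi_2(X)=\Zb/2$. Let $z$ be the generator.

By (K2), the cyclotomic local systems give a local system $P$ on $X$ with fiber $I_{\Qb/\Zb}$. By (K1), the group $\pi_{-1}P=\Zb/2$ is generated by the odd line, on which $z$ acts by $-1$. So $d_z$ is nonzero on $\pi_{-1}P$.

Suppose the pro-2 part of $\pi_j(\Pi)$ vanished for all large $j$. Then $\pi_j(X)$ would be uniquely 2-divisible for all large $j$. Since $h^m(I_{\Qb/\Zb};2)=0$ for $m\geq1$, Proposition \ref{prop:spectral} would give $d_z=0$ on $\pi_{-1}P$. This is a contradiction.
\end{proof}

\subsection{Tannaka-Krein reconstruction}

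Finally we return to reconstruction. Let $\CS$ be the presentable tower generated by $\sVect$. For a finite $m$-group $\CG$, the forgetful functor $\omega\colon\fun(\mathrm B\CG,\CS_m)\to\CS_m$ comes with a canonical map $\CG\to\Aut^\otimes(\omega)$ to its $\CS_m$-linear symmetric monoidal automorphisms. This is the analogue of the map shown in \cite{HZ23} to be an equivalence for 2-groups acting on $2\vect$.

\begin{cor}\label{cor:TK}
Let $m\geq5$, and let $\CG$ be the finite $m$-group with $\mathrm B\CG=K(\Zb/2,m)$. Then $\Aut^\otimes(\omega)$ is not equivalent to $\CG$.
\end{cor}

\begin{proof}
The root of unity $-1\in\bk$ gives a higher Fourier transform for $\CS_m$ \cite{BCSY24}. As explained after Theorem D in \cite{Kei26}, it identifies the space of $\CS_m$-algebra maps $\fun(K(\Zb/2,m),\CS_m)\to\CS_m$ with $\Map(H\Fb_2,\pic(\CS_m))$. The loop space at $\omega$ is $\Aut^\otimes(\omega)$. Hence
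\[
\pi_{m-1-j}\Aut^\otimes(\omega)\simeq H^j(\CS;\Zb/2),\qquad 0\leq j\leq m-1 .
\]
By Example \ref{expl:strict} and Proposition \ref{prop:first}, this group is nonzero for some $1\leq j\leq4$. But the homotopy of $\CG$ is concentrated in degree $m-1$.
\end{proof}

\end{document}
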